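\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Remark}{Remark}[section]
\def\R{\mathbb R}
\def\N{\mathbb N}
\def\TT{\mathbb T}
\def\eps{\varepsilon}
\def\a{\mathbf a}
\def\e{\mathbf e}
\def\bb{\mathbf b}
\def\bn{\mathbf n}
\def\bj{\mathbf j}
\def\XX{\mathcal X}
\def\CC{\mathcal C}
\def\EE{\mathcal E}
\def\OO{\mathcal O}
\def\PP{\mathcal P}
\def\ZZ{\mathcal Z}
\def\cT{\mathcal T}
\def\cJ{\mathcal J}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{A universal Allen-Cahn system and the shape of its limit interfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
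\maketitle

\noindent{\small{\bf Abstract.}
We study the elliptic systems
$$-\eps^2\Delta u(x)+\nabla W(u(x))=0,\qquad x\in\Omega\subset\R^n,$$
with a multi-well potential $W:\R^m\to\R$, and we determine the smooth interfaces, with smooth stress, on which solutions can concentrate as $\eps\to0$. The stress carried by such an interface is in equilibrium and obeys an algebraic inequality. Using the Nash embedding theorem we prove that there is no other restriction: in each dimension, one double well potential produces all the interfaces with these two properties. In particular, for $n\ge3$ limit interfaces satisfy no differential equation, and in $\R^3$ every negatively curved surface is locally a limit interface.}

\section{Introduction}

This paper deals with the systems
\begin{equation}\label{AC}
-\eps^2\Delta u(x)+\nabla W(u(x))=0,\qquad x\in\Omega\subset\R^n,
\end{equation}
where $n\ge2$, $\eps>0$ is small and $W\in C^\infty(\R^m,\R)$ is such that
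\begin{description}
\item[$(W_1)$] $W\ge0$ has finitely many zeros, and $D^2W$ is positive definite at each of them;
\item[$(W_2)$] $\liminf_{|\xi|\to\infty}W(\xi)>0$.
\end{description}
The zeros of $W$ represent the pure phases of a material. As $\eps\to0$ the energy concentrates on interfaces between them, and the basic problem is to find the law which these interfaces obey. The local models are the \emph{layered solutions}. These are entire solutions for $\eps=1$ which tend to two zeros $\a_\pm$ as $\nu\cdot x\to\pm\infty$, for some unit vector $\nu$, uniformly in the other variables.

For scalar $u$ the law is known. J.~Hutchinson and Y.~Tonegawa \cite{HT} proved that limit interfaces are generalized minimal hypersurfaces, and F.~Pacard and M.~Ritor\'e \cite{PR} proved that nondegenerate separating minimal hypersurfaces are limit interfaces. Minimizers of systems lead to minimal interfaces as well, see S.~Baldo \cite{Ba} and I.~Fonseca and L.~Tartar \cite{FT}.

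Systems, however, have layered solutions which are not one dimensional. Such solutions were found by S.~Alama, L.~Bronsard and C.~Gui \cite{ABG} and by M.~Schatzman \cite{Sch}. F.~Alessio \cite{Al} constructed layered solutions which are periodic along the interface and have a prescribed Hamiltonian. This Hamiltonian is, up to sign, the tension of the interface, and the tension is smaller than the energy per unit length. F.~Bethuel, D.~Liu and R.~Oliver-Bonafoux \cite{BLO} obtained periodic solutions without symmetry and pointed out that they violate the equipartition of energy. Nevertheless, F.~Bethuel \cite{Be} proved that for $n=2$ the limit interfaces of arbitrary solutions are stationary networks of segments. We refer to \cite{DFWW} for the parabolic problem in the plane and to \cite{LT} for a particular system which converges to Brakke's flow. When $n\ge3$, a periodic layered solution pulls with different forces in different tangent directions, so there is no reason to expect minimal surfaces.

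\medskip
Here we find what replaces the minimal surface equation. With a solution of \eqref{AC} we associate the energy density and the stress tensor
$$e_\eps(u)=\frac\eps2|\nabla u|^2+\frac1\eps W(u),\qquad T_\eps(u)=e_\eps(u)I-\eps(\partial_iu\cdot\partial_ku)_{ik}.$$
The latter is divergence free (see \cite{Ali}). By a \emph{bounded sequence} we mean solutions $u_k$ of \eqref{AC}, with a fixed $W$ and $\eps=\eps_k\to0$, which are bounded in $L^\infty(\Omega)$ and have bounded energy. Along a subsequence,
$$e_{\eps_k}(u_k)\,dx\rightharpoonup\mu,\qquad T_{\eps_k}(u_k)\,dx\rightharpoonup\cT=\hat T\mu$$
as measures in $\Omega$. We call $\cT$ the \emph{limit stress} and the support of $\mu$ the \emph{limit interface}.

Given a smooth hypersurface $\Sigma$, we denote by $\delta_\Sigma$ its area measure, by $\nu$ a unit normal, and we put $P=I-\nu\otimes\nu$, $A=\nabla_\Sigma\nu$, $H=\tr A$. The extreme principal curvatures are $\kappa_{\min}$ and $\kappa_{\max}$. The following restrictions are elementary.

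\begin{Theorem}\label{T:nec}
Let $W$ satisfy $(W_1)$ and let $(\mu,\cT)$ be the limit of a bounded sequence. Then $\dv\cT=0$ and, for some $c>0$,
$$\hat T\le I,\qquad\tr\hat T\ge n-2+c\qquad\mu\text{-almost everywhere}.$$
If the limit interface is a smooth hypersurface $\Sigma$, then $\hat T\nu=0$ $\mu$-almost everywhere, and at every point of $\Sigma$ either $A=0$ or
\begin{equation}\label{law}
\kappa_{\min}<H<\kappa_{\max}.
\end{equation}
\end{Theorem}

Our main result is a converse. Let $D,E\subset\R^n$ be open sets such that $E$ has smooth boundary $\Sigma=D\cap\partial E$ in $D$. A smooth function $F$ and a smooth field $T$ of symmetric $n\times n$ matrices on $\Sigma$ will be called \emph{admissible} if
$$\dv(T\delta_\Sigma)=0\text{ in }D,\qquad T\nu=0,\qquad FP-T>0\text{ on }\nu^\perp,\qquad\tr T>(n-2)F.\leqno(*)$$

\begin{Theorem}\label{T:main}
For every $n\ge2$ there exist $m\in\N$ and a potential $W\in C^\infty(\R^m)$, satisfying $(W_1)$, $(W_2)$ and having exactly two zeros $\a_\pm$, with the following property. For every $\Sigma=D\cap\partial E$, every admissible pair $(F,T)$ and every open set $\Omega\Subset D$, there are a constant $\Lambda>0$ and a bounded sequence $(u_k)$ of solutions of \eqref{AC} in $\Omega$ such that
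$$\mu=\Lambda F\delta_\Sigma,\qquad\cT=\Lambda T\delta_\Sigma.$$
Moreover $u_k\to\a_+$ in $\Omega\cap E$ and $u_k\to\a_-$ in $\Omega\setminus\overline E$, locally uniformly.
\end{Theorem}

The potential is chosen once, before the interface. The two theorems together give a classification, in which $\lambda_{\max}(T)$ is the largest eigenvalue of $T$ on $\nu^\perp$.

\begin{Corollary}\label{C:iff}
Let $T$ be a smooth, nowhere vanishing field of symmetric matrices on $\Sigma=D\cap\partial E$. The following are equivalent:
\begin{description}
\item[$(i)$] in every $\Omega\Subset D$, a positive multiple of $T\delta_\Sigma$ is a limit stress for some potential satisfying $(W_1)$;
\item[$(ii)$] the same is true for the potential of Theorem \ref{T:main};
\item[$(iii)$] $\dv(T\delta_\Sigma)=0$, $T\nu=0$ and $\tr T>(n-2)\lambda_{\max}(T)$.
\end{description}
\end{Corollary}

\begin{Corollary}\label{C:curv}
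If a smooth hypersurface satisfies \eqref{law} at a point, then a neighbourhood of that point is a limit interface for the potential of Theorem \ref{T:main}.
\end{Corollary}

Thus the minimal surface equation is replaced by the open condition \eqref{law}. For $n=2$ this condition is empty, in agreement with \cite{Be}. Even then Theorem \ref{T:main} shows that, up to a constant factor, the energy density along a segment can be any smooth function larger than the tension. For $n=3$, \eqref{law} says that the Gauss curvature is negative. There are also global examples: the graph of every harmonic function of two variables is a limit interface in bounded domains (Remark \ref{R:ex}). Finally, the exponent $n-2$ in the weak monotonicity formula of \cite{Ali} cannot be improved for our potential, even in the limit $\eps\to0$ (Remark \ref{R:mon}).

The number $m$ is large, and we make no claim about a prescribed potential, such as those on $\R^2$ in \cite{Al}, or about singular interfaces. The potential of Theorem \ref{T:main} is not claimed to be coercive. For any given interface it can be replaced by one which is a coercive polynomial outside a compact set (Remark \ref{R:coer}).

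\medskip
Let us describe the proof. We use layered solutions $u(x)=U(\nu\cdot x,Kx)$, where $U(t,\theta)$ is periodic in $\theta\in\R^N$ and the rows of the matrix $K$ are wave vectors tangent to the interface. Such a solution has an energy $F$ per unit area and carries currents $J$, conjugate to the phases $\theta$. Its stress is $T=FP-J^{\top}K$, and along any family of these solutions $dF=J:dK$. We show in Section 2 that this relation and some inequalities suffice for a family to be realized by a potential.

On a curved interface $K$ is the gradient of the phases and the currents must be divergence free. We choose a family for which these equations are extremely degenerate. The first $n$ phases are the coordinates of $\R^n$. Their wave vectors are constrained as in an inextensible sheet, so that $T$ is a free Lagrange multiplier. Further phases make $F$ a null Lagrangian. As a result, \emph{every} admissible pair solves the equations at leading order.

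In Section 3 we turn these formal solutions into exact ones, at the price of a perturbation of the potential which tends to zero in $C^\infty$. The perturbations needed for different interfaces can be given disjoint supports. In Section 4 we add up countably many of them and conclude by density.

The idea of prescribing the metric induced by a solution, recovering the solution from the Nash theorem and only then defining the potential is due to T.~Tao, who used it for wave equations and potential well dynamics \cite{T1,T2}. Identity \eqref{E2} and Lemma \ref{L:ext}$(i)$ below are versions of his argument. The comparison of gradient and potential energies behind Theorem \ref{T:nec} has a planar counterpart in \cite{Be}.

\section{The flat problem}

In this section we construct a potential $W_0$ with a large family of layered solutions. We first fix our tools. All maps and tensors are smooth.

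The metric induced by $U:\XX\to\R^m$ is $U^*\delta=\langle dU,dU\rangle$. The map $U$ is \emph{free} if its first and second partial derivatives are linearly independent at each point. Equivalently, the $2$-jets of its components and of the constant $1$ span all $2$-jets at each point. The restriction of a free map to a submanifold is free. We use two classical results.
\begin{description}
\item[$(N_1)$] Every Riemannian manifold has an isometric immersion into $\R^{m_0}$, where $m_0$ depends only on the dimension (Nash \cite{Na}).
\item[$(N_2)$] Let $U_j\to U$ in $C^\infty_{loc}(\XX,\R^m)$, with $U$ free. Let $h_j$ be symmetric tensors, supported in one compact set and tending to $0$ in $C^\infty$, and fix a neighbourhood of that set. For large $j$ there are maps $U_j'$, equal to $U_j$ outside this neighbourhood, with $(U_j')^*\delta=U_j^*\delta+h_j$ and $U_j'\to U$ in $C^\infty_{loc}$.
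\end{description}
The second is Nash's perturbation theorem, with the continuity and locality properties established in \cite[\S2.3.2]{Gr}; see also \cite{Gu}.

Given vector fields $X_1,\dots,X_n$ on $\XX$, a symmetric tensor $G$ and a function $e$, we define a $1$-form, linear in $(G,e)$, by
\begin{equation}\label{E1}
\EE(G,e)(Y)=\sum_i\big[X_i\,G(X_i,Y)-G(X_i,[X_i,Y])\big]-Ye.
\end{equation}
The product rule shows that, if $G=U^*\delta$ and $e=w+\frac12\sum_iG(X_i,X_i)$, then
\begin{equation}\label{E2}
\EE(G,e)=\Big\langle\sum_iX_i^2U,\,dU\Big\rangle-dw.
\end{equation}

A triple $(U,w,\Xi)$, with $w:\XX\to\R$ and $\Xi:\XX\to\R^m$, is \emph{compatible} if $dw=\langle\Xi,dU\rangle$. A potential $W$ \emph{fits} the triple at $y$ if $W(U(y))=w(y)$ and $\nabla W(U(y))=\Xi(y)$.

\begin{Lemma}\label{L:ext}
Let $U:\XX\to\R^m$ be an embedding, $\CC\subset\XX$ compact, $\OO\supset U(\CC)$ open and $W_1\in C^\infty(\R^m)$.
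\begin{description}
\item[$(i)$] If $(U,w,\Xi)$ is compatible and $w>0$ on $\CC$, there is $R\in C_c^\infty(\OO)$ such that $W_1+R\ge\min\{W_1,\frac12\min_\CC w\}$, and $W_1+R$ fits the triple on $\CC$ and wherever $W_1$ does.
\item[$(ii)$] Let compatible triples $(U_j,w_j,\Xi_j)$ converge in $C^\infty_{loc}$ to $(U,W_1\circ U,\nabla W_1\circ U)$, and let $\CC'\subset\XX$ be compact. For large $j$ there are $R_j\in C_c^\infty(\OO)$, with $R_j\to0$ in $C^\infty(\R^m)$, such that $W_1+R_j$ fits the $j$-th triple on $\CC$ and at the points of $\CC'$ where $W_1$ does.
\end{description}
\end{Lemma}

\begin{proof}
Put $w'=w-W_1\circ U$ and $\Xi'=\Xi-\nabla W_1\circ U$, so that $dw'=\langle\Xi',dU\rangle$. Let $\XX'\Subset\XX$ be an open neighbourhood of $\CC$. On a thin tubular neighbourhood of $U(\XX')$ set
$$\hat R(U(y)+\eta)=w'(y)+\langle\Xi'(y),\eta\rangle,\qquad\eta\perp dU(T_y\XX).$$
Then $\hat R\circ U=w'$ and $\nabla\hat R\circ U=\Xi'$. Multiply $\hat R$ by a cut-off function with values in $[0,1]$ and equal to $1$ near $U(\CC)$. We take its support in $\OO$, disjoint from $U(\XX\setminus\XX')$, and so close to $U(\CC)$ that $W_1+\hat R\ge\frac12\min_\CC w$ there. This gives $(i)$.

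For $(ii)$ take $\XX'\supset\CC\cup\CC'$. For large $j$ the maps $U_j|_{\XX'}$ are embeddings with tubular neighbourhoods of a fixed radius, and their tubular coordinates converge smoothly. Since $(w_j',\Xi_j')\to0$, the same construction with a fixed cut-off function gives $R_j\to0$.
\end{proof}

We now introduce the parameters of the family. Consider the quadruples $(x,\nu,B,T)$, where $x\in\R^n$, $|\nu|=1$, $T$ is a symmetric matrix with $T\nu=0$, and $B$ is a family of vectors $B_{ac}=-B_{ca}\in\nu^\perp$, $1\le a,c\le n$, with components $B_{aci}$. Put
$$\tau_{ac}=\nu_a\e_c-\nu_c\e_a,\qquad\bb_a=\sum_cB_{acc},\qquad C_{ik}=\sum_a\nu_aB_{aik},\qquad F=\nu\cdot\bb=\sum_{a<c}\tau_{ac}\cdot B_{ac}.$$
Let $\PP$ be the set of quadruples for which $FP-T>0$ on $\nu^\perp$ and $\tr T>(n-2)F$. It is a submanifold of a Euclidean space. Let $N=n^2+n$, and define on $\PP$ two $N\times n$ matrices $K$ and $J$, whose rows form three groups:
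\begin{equation}\label{KJ}
\begin{array}{c|c|c}
\text{index}&\text{row of }K&\text{row of }J\\ \hline
1\le a\le n&P\e_a&(FI-T-C)\e_a-\nu_a\bb\\
a<c&B_{ac}&\tau_{ac}\\
a\le c&P(x_a\e_c+x_c\e_a)&0
\end{array}
\end{equation}

\begin{Lemma}\label{L:alg}
On $\PP$ we have $K\nu=J\nu=0$, $J^\top K=FP-T$ and $dF=J:dK$. Moreover there is a smooth field $\overline M$ of positive definite $N\times N$ matrices with $\overline MK=J$ and $F>\tr(K^\top\overline MK)$.
\end{Lemma}

\begin{proof}
Since $C\nu=C^\top\nu=0$, all the rows are orthogonal to $\nu$. The first group contributes $FP-T-C$ to $J^\top K$ and the second contributes $C$.

Next, $dF=\sum_{a<c}\tau_{ac}\cdot dB_{ac}+\bb\cdot d\nu$. If $J_a$ are the rows of the first group, then $\sum_a\nu_aJ_a=F\nu-\bb$, and therefore
$$\sum_aJ_a\cdot d(P\e_a)=-\sum_a\nu_aJ_a\cdot d\nu=\bb\cdot d\nu.$$
Hence $dF=J:dK$.

Finally put $\overline M=J(FP-T)^{-1}J^\top+\Pi$. Here the inverse is taken on $\nu^\perp$, and $\Pi$ is the orthogonal projection onto the orthogonal complement of the range of $K$, which has constant rank $n-1$. Then $\overline MK=J$. If $y\cdot\overline My=0$, then $y=Ky'$ and $(FP-T)y'=J^\top y=0$, so $y=0$. Also $\tr(K^\top\overline MK)=(n-1)F-\tr T<F$.
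\end{proof}

\begin{Remark}\label{R:not}
We fix some notation. Let $\PP_1\Subset\PP_2\Subset\cdots$ be open sets exhausting $\PP$. We add a dummy parameter $v$ and write $z=(x,\nu,B,T,v)$. For each \emph{level} $\ell\ge1$ we set
$$\ZZ_\ell=\PP_{\ell+1}\times(\ell,\ell+1),\qquad\CC_\ell=\overline{\PP_\ell}\times[\ell+\tfrac14,\ell+\tfrac34],\qquad\XX_\ell=\ZZ_\ell\times\R\times\TT^N,$$
where $\TT=\R/2\pi\mathbb Z$. On $\XX_\ell$, with variables $(z,t,\theta)$, we use the fields
$$X_i=\nu_i\partial_t+\sum_jK_{ji}\partial_{\theta_j}.$$

For $s=1,2,3$ let $\Phi_s$ be a smooth, positive, radially decreasing function on $\R^n$ which agrees, outside the unit ball, with the fundamental solution of $-\Delta+s$. Each of its derivatives is $O(e^{-|x|})$. For $\omega\in\mathbb Z^N$ put
$$\beta_{s,\omega}(z,t)=\int_{\nu^\perp}\Phi_s(t\nu-y)\,e^{i\omega\cdot Ky}\,dy.$$
This function is smooth, real and even in $t$, and
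$$\beta_{s,\omega}=\frac{e^{-\lambda_s|t|}}{2\lambda_s}\quad\text{for }|t|\ge1,\qquad\lambda_s=\big(s+|K^\top\omega|^2\big)^{1/2}.$$
The function $\beta=\beta_{1,0}$ depends only on $t$, is positive and is decreasing in $|t|$. For $s=4,5,6$ put $\beta_{s,\omega}=t^{s-4}\eta(t)$, where $\eta$ is even, positive in $(-2,2)$ and zero elsewhere. Finally let $q$ be odd, with $q(t)=1$ for $t\ge1$.
\end{Remark}

Define
$$\Psi(z,t,\theta)=\Big(q(t),\ \big(z^\alpha\beta_{s,\omega}(z,t)\,e^{i\omega\cdot\theta}\big)_{\alpha,\omega,s}\Big).$$
Here $1\le s\le6$, the $z^\alpha$ are the monomials of degree at most $2$ in the Euclidean coordinates of $z$, and $\omega$ ranges over the vectors with nonnegative integer entries of sum at most $2$.

We identify $\mathbb C$ with $\R^2$. The target $\R^m$ will be the product of the target of $\Psi$ with $\mathbb C^{m_0}$, where $m_0$ is given by $(N_1)$ for the dimension of $\XX_\ell$. Thus $m$ depends only on $n$. Let $\xi_1$ be the first coordinate of $\R^m$. Let $\xi_0$ and $\xi_v$ be the real coordinates in which $\Psi$ has the components $\beta(t)$ and $v\beta(t)$. Our reference potential is
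$$W_*(\xi)=\tfrac14(\xi_1^2-1)^2+\tfrac12\sum s_\iota|\xi_\iota|^2.$$
The sum runs over all the complex coordinates, with $s_\iota=s$ for those of type $s\le3$ and $s_\iota=1$ for the others. Its zeros are $\a_\pm=(\pm1,0,\dots,0)$. For $|t|\ge2$ we have
\begin{equation}\label{tail}
\sum_iX_i^2\Psi=\nabla W_*(\Psi),\qquad|\partial_t\Psi|^2-\tfrac12\sum_i|X_i\Psi|^2=W_*(\Psi).
\end{equation}

\begin{Lemma}\label{L:free}
$\Psi$ is a free embedding of $\XX_\ell$.
\end{Lemma}

\begin{proof}
We can recover $(z,t,\theta)$ from $\Psi$ by locally smooth formulas. Dividing the components with $\omega=0$, $s=1$ by $\xi_0$ gives $z$. For $|t|<2$, the components of types $4$ and $5$ give $t$ and $\theta$. For $|t|>1$, they are given by $\xi_0$, $\xi_1$ and the components of type $1$. The components $\eta(t)$, $q(t)$ tell which case applies, so $\Psi$ is an embedding.

For freeness, note that the $z^\alpha$ span the $2$-jets in $z$ and the $e^{i\omega\cdot\theta}$ span the complex $2$-jets in $\theta$. Where $|t|<2$, the functions $t^j\eta$, $j\le2$, span the $2$-jets in $t$, and we conclude by taking products. Let $|t_0|>1$ and fix $\omega$. The numbers $\lambda_1,\lambda_2,\lambda_3$ are distinct. By Vandermonde's determinant, a sum $\sum_{s\le3}f_s(z)\beta_{s,\omega}(z,t)$ can be given any second order Taylor polynomial in $t-t_0$ with coefficients smooth in $z$. Only the $2$-jets of the $f_s$ matter, so these sums with quadratic $f_s$ span the $2$-jets in $(z,t)$. We conclude again by taking products.
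\end{proof}

We now add components which give the family the required energy and currents.

\begin{Proposition}\label{P:flat}
For each $\ell$ there are $\Lambda_\ell>0$, a function $w$ on $\XX_\ell$ and a bounded map $U=(\Psi,V):\XX_\ell\to\R^m$, with $V=0$ for $|t|\ge3$, such that:
\begin{description}
\item[$(i)$] $U^*\delta=e\,dt^2+2\gamma\,dt+M(d\theta,d\theta)+G_z$, where $\gamma$ and $G_z$ are a $1$-form and a symmetric tensor in $z$. All coefficients are independent of $\theta$; $e,M,G_z$ are even in $t$ and $\gamma$ is odd;
\item[$(ii)$] $w=\frac12(e-\tr K^\top MK)$, $\int_\R e\,dt=\Lambda_\ell F$ and $\int_\R M\,dt=\Lambda_\ell\overline M$;
\item[$(iii)$] the triple $(U,w,\sum X_i^2U)$ is compatible, and $W_*$ fits it for $|t|\ge3$.
\end{description}
Moreover there is one potential $W_0\in C^\infty(\R^m)$ which fits this triple on $\CC_\ell\times\R\times\TT^N$ for every $\ell$, and satisfies
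\begin{equation}\label{W0}
W_0=W_*\ \text{ on }\{\xi_0\le\beta(4)\},\qquad W_0\ge\tfrac14\beta(6)^2\ \text{ on }\{\xi_0\ge\beta(6)\}.
\end{equation}
\end{Proposition}

\begin{proof}
Let $G$ be a tensor of the form in $(i)$. Using $K\nu=0$ and $\nu\cdot d\nu=0$ in \eqref{E1}, we find that $\EE(G,e)$ vanishes on $\partial_t$ and on the $\partial_{\theta_j}$, and that it vanishes in the directions $z$ exactly when
\begin{equation}\label{ode}
\partial_t\gamma=d_ze-MK:d_zK.
\end{equation}
Also $e-\frac12\sum G(X_i,X_i)$ is the function $w$ in $(ii)$. The metric $\Psi^*\delta$ has the form in $(i)$, with coefficients $e_\Psi,\gamma_\Psi,M_\Psi$. By \eqref{E2} and \eqref{tail}, they satisfy \eqref{ode} for $|t|\ge2$.

Let $\chi$ be even, equal to $1$ on $[-2,2]$ and supported in $[-3,3]$. Let $\rho\ge0$ be even, supported in $(-1,1)$, with $\int\rho=1$. Set
$$e_g=c+\tfrac12|K|^2+\rho(t)e_1(z),\qquad M_g=I+\rho(t)M_1(z),$$
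$$e=e_\Psi+m_0\chi'^2+\chi^2e_g,\qquad M=M_\Psi+\chi^2M_g,$$
where $c$ is a constant and $e_1,M_1$ are determined by $\int e\,dt=\Lambda_\ell F$ and $\int M\,dt=\Lambda_\ell\overline M$. Then
$$2w=\big(e_\Psi-\tr K^\top M_\Psi K\big)+m_0\chi'^2+\chi^2\big(c-\tfrac12|K|^2\big)+\rho\,\big(e_1-\tr K^\top M_1K\big).$$
For $|t|\ge2$ the first term is $2W_*(\Psi)\ge\beta(t)^2$. Since $\ZZ_\ell$ is relatively compact in $\PP\times\R$, we can fix $c$ so large that the first three terms add up to at least $\beta(t)^2$ everywhere. The differences $e_1-\Lambda_\ell F$ and $M_1-\Lambda_\ell\overline M$ are bounded and independent of $\Lambda_\ell$. By Lemma \ref{L:alg} we can fix $\Lambda_\ell$ so large that $M_1>0$ and $e_1>\tr K^\top M_1K$. Thus $w\ge\frac12\beta(t)^2$.

Define $\gamma$ by integrating \eqref{ode} from $t=-\infty$. The integral of the right-hand side over $\R$ is $\Lambda_\ell(dF-J:dK)=0$, so $\gamma$ is odd and tends to $0$ at both ends. For $|t|\ge2$ the added terms do not change the right-hand side of \eqref{ode}, because $d_z\frac12|K|^2=K:d_zK$. Hence $\gamma=\gamma_\Psi$ there. For a large constant $c'$,
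$$g=e_g\,dt^2+2(\gamma-\gamma_\Psi)\,dt+M_g(d\theta,d\theta)+c'|dz|^2$$
is therefore a Riemannian metric on $\XX_\ell$. Let $\phi$ be an isometric immersion given by $(N_1)$ and put
$$V=\chi(t)\big(e^{i\phi_1},\dots,e^{i\phi_{m_0}}\big).$$
Then $V^*\delta=m_0\chi'^2dt^2+\chi^2g$. So $U^*\delta$ has the coefficients $e,\gamma,M$, and $(i)$--$(iii)$ follow from \eqref{E2}, \eqref{ode} and \eqref{tail}.

Finally apply Lemma \ref{L:ext}$(i)$ to $W_*$, the compact set $\CC_\ell\times[-3,3]\times\TT^N$ and the open set $\{\xi_0>\beta(4),\ \ell<\xi_v/\xi_0<\ell+1\}$. As $\ell$ varies these open sets are disjoint and locally finite, and the image of $\XX_\ell$ meets only the $\ell$-th one. Let $W_0$ be $W_*$ plus the sum of the perturbations obtained. Since $W_*\ge\frac12\xi_0^2$ and $w\ge\frac12\beta(3)^2$ for $|t|\le3$, we get \eqref{W0}.
\end{proof}

In particular, for $z\in\CC_\ell$ the map $x\mapsto U(z,\nu\cdot x,Kx)$ is a layered solution for $W_0$, with energy $\Lambda_\ell F$ and stress $\Lambda_\ell T$ per unit area.

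\section{Curved solutions}

In this section we fix $\Sigma=D\cap\partial E$, an admissible pair $(F,T)$ and an open set $O\Subset D$. We refer to these as a \emph{datum over} $O$. Let $r$ be the signed distance from $\partial E$, positive in $E$, and let $\nu=\nabla r$ on $\Sigma$.

Choose compact domains with smooth boundary $S_0\subset S_1\subset S_2$ in $\Sigma$, each contained in the interior of the next, with $\Sigma\cap\overline O$ in the interior of $S_0$. Every component of these domains has nonempty boundary. Indeed $(*)$ implies $\tr T>0$, whereas testing $\dv(T\delta_\Sigma)=0$ with the field $x$ would give $\int\tr T=0$ on a closed component. Hence the Dirichlet problem for $\Delta_\Sigma$ is uniquely solvable on each $S_i$.

\begin{Lemma}\label{L:lift}
There are a free map $\Theta:S_2\to\R^N$ and an embedding $p\mapsto(p,\nu(p),B(p),T(p))$ of $S_2$ into $\PP$ along which the function $F$ of Section 2 is the given one, $K=\nabla_\Sigma\Theta$, and every row of $J$ is divergence free on $\Sigma$.
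\end{Lemma}

\begin{proof}
Let $Y$ be a tangent field on $S_2$ with $\dv_\Sigma Y=F$, for instance a gradient. Put $\vartheta_{ac}=\nu_aY_c-\nu_cY_a$, $B_{ac}=\nabla_\Sigma\vartheta_{ac}$ and
$$\Theta=\big((x_a)_a,\ (\vartheta_{ac})_{a<c},\ (x_ax_c)_{a\le c}\big).$$
This map is free because it contains all the monomials of degree $1$ and $2$, and $K=\nabla_\Sigma\Theta$ by \eqref{KJ}.

Let $\varphi$ be a test function supported in a small ball centred in the interior of $S_2$. Then $\tau_{ac}\cdot\nabla\varphi$ is the normal component of the divergence free field $\e_a\partial_c\varphi-\e_c\partial_a\varphi$. Its integral over $\Sigma$ is thus zero, that is, $\dv_\Sigma\tau_{ac}=0$. Since $Y=\sum_{a<c}\vartheta_{ac}\tau_{ac}$, we obtain $F=\sum_{a<c}\tau_{ac}\cdot B_{ac}$. By $(*)$ the quadruples lie in $\PP$.

It remains to treat the rows $J_a$ of the first group. Extend $\vartheta$ to be constant along the normals, and consider the field $Z$ with components
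$$Z_k=\sum_i\big(\partial_i\vartheta_{ki}\,\partial_a\varphi+\partial_a\vartheta_{ik}\,\partial_i\varphi\big)-\delta_{ka}\sum_{i,c}\partial_c\vartheta_{ic}\,\partial_i\varphi.$$
The antisymmetry of $\vartheta$ gives $\dv Z=0$, and on $\Sigma$ we have $Z\cdot\nu=(J_a+T\e_a)\cdot\nabla\varphi$. Hence $J_a+T\e_a$ is divergence free. So is $T\e_a$, by $(*)$.
\end{proof}

We say that the datum has \emph{level} $\ell$ if these choices can be made with image in $\PP_\ell$. Every datum has some level. We fix one, together with an open interval $\mathcal I\subset(\ell+\frac14,\ell+\frac34)$ and $v\in\mathcal I$. This defines $z(p)\in\CC_\ell$. We write $\Lambda=\Lambda_\ell$ and
$$U_0(p,t,\theta)=U(z(p),t,\theta),\qquad w_0(p,t)=w(z(p),t).$$
The map $U_0$ is a free embedding.

\begin{Remark}\label{R:coord}
Near $S_1$ we use the coordinates $x=p+\eps t\nu(p)$, and we extend $\Theta$, $\nu$, $P$ to be constant along the normals. Let $K_\eps=D\Theta(x)$, an $N\times n$ matrix with kernel $\R\nu$. For functions of $(x,\theta)$ we set
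$$X_i=\eps\partial_{x_i}+\sum_j(K_\eps)_{ji}\,\partial_{\theta_j}.$$
If $u(x)=\mathcal U(x,\Theta(x)/\eps)$, then $\eps\partial_iu=X_i\,\mathcal U$. In the coordinates $(p,t,\theta)$, the field $\eps\partial_{x_i}$ is $\nu_i\partial_t$ plus $\eps$ times the tangent field $(P+\eps tA)^{-1}P\e_i$. So the $X_i$ are smooth in $\eps$ through $\eps=0$, where they become the fields of Section 2. We write $\EE_\eps$ for the corresponding form \eqref{E1}.

For $\eps\neq0$ the fields $X_i,\partial_{\theta_j}$ form a commuting frame. If $(G,e)$ is independent of $\theta$, define $\cT_{ik}=e\delta_{ik}-G(X_i,X_k)$ and $\cJ_j=\sum_iG(X_i,\partial_{\theta_j})\e_i$. Then
\begin{equation}\label{cons}
\EE_\eps(G,e)(\partial_{\theta_j})=\eps\dv\cJ_j,\qquad\EE_\eps(G,e)(X_k)=-\eps(\dv\cT)_k.
\end{equation}

The symbol $O(\eps^k)$ will mean that a function of $(p,t)$, and each of its derivatives, is bounded by a constant times $\eps^k$ for $p\in S_1$ and $|t|\le8$. The operators $\eps\partial_{x_i}$ preserve this class.
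\end{Remark}

We first build an approximate solution which is exact away from the interface. Let $\zeta$ be a cut-off function supported in the interior of $S_2$ and equal to $1$ near $S_1$. For $s\le3$ and small $\eps\ne0$ of either sign, put
$$\psi_\eps^{\alpha,\omega,s}(x)=|\eps|^{1-n}\int_{S_2}\Phi_s\Big(\frac{x-p'}\eps\Big)\,\zeta(p')\,z(p')^\alpha\,e^{i\omega\cdot\Theta(p')/\eps}\,dp'.$$
Omitting the indices, we have
\begin{equation}\label{dec}
\eps^2\Delta\psi_\eps=s\psi_\eps\quad\text{where }|r|>|\eps|,\qquad|\psi_\eps|+|\eps\nabla\psi_\eps|\le Ce^{-|r|/(2|\eps|)}.
\end{equation}
Let $\tilde U_\eps$ be obtained from $U_0$ by replacing each component of type $s\le3$ with
$$\psi_\eps(p+\eps t\nu)\,e^{i\omega\cdot(\theta-\Theta(p)/\eps)}.$$
Put
$$\tilde w_\eps=w_0+W_*(\tilde U_\eps)-W_*(U_0),\qquad\tilde G=\tilde U_\eps^*\delta,\qquad\tilde e=\tilde w_\eps+\tfrac12\sum_i\tilde G(X_i,X_i).$$
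These are independent of $\theta$. Let $\tilde\cT$ and $\tilde\cJ_j$ be the associated stress and currents.

\begin{Lemma}\label{L:app}
The map $\tilde U_\eps$ is smooth in $(\eps,p,t,\theta)$ through $\eps=0$, where it equals $U_0$. For $|t|\ge3$ the potential $W_*$ fits $(\tilde U_\eps,\tilde w_\eps,\sum X_i^2\tilde U_\eps)$. As a function of $x$, $\tilde\cT$ is the same for $\eps$ and $-\eps$. Finally, as $\eps\to0^+$,
\begin{equation}\label{weak}
\eps^{-1}(\tilde e,\tilde\cT,\tilde\cJ_j)\,dx\rightharpoonup\Lambda(F,T,J_j)\,\delta_\Sigma
\end{equation}
in a fixed tubular neighbourhood of the interior of $S_1$.
\end{Lemma}

\begin{proof}
Split the integral defining $\psi_\eps(p+\eps t\nu)e^{-i\omega\cdot\Theta(p)/\eps}$ with a cut-off function of $|p'-p|$. The far part is exponentially small with all its derivatives. In the near part substitute $p'=\exp_p(\eps y)$. The quotients $(p'-p)/\eps$ and $(\Theta(p')-\Theta(p))/\eps$ are smooth in $(\eps,p,y)$, their derivatives grow at most polynomially in $y$, and the first has length at least $|y|/2$. We can therefore differentiate under the integral. At $\eps=0$ we obtain $z(p)^\alpha\beta_{s,\omega}(z(p),t)$.

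The second claim follows from \eqref{dec} and Proposition \ref{P:flat}$(iii)$.

The substitution $(\eps,t,\theta)\mapsto(-\eps,-t,-\theta)$ fixes $x$ and reverses the $X_i$. It conjugates the components of type $s\le3$, both in $U_0$ and in $\tilde U_\eps$. By Proposition \ref{P:flat}$(i)$ it preserves $U_0^*\delta$ and $w_0$. Hence it preserves $\tilde G$, $\tilde w_\eps$ and $\tilde\cT$.

At $\eps=0$ we have $\tilde e=e$ and $\tilde\cT=eP-K^\top MK$, and the $\tilde\cJ_j$ are the rows of $MK$. By Proposition \ref{P:flat}$(ii)$ and Lemma \ref{L:alg}, their integrals in $t$ are $\Lambda F$, $\Lambda T$ and $\Lambda J_j$. By \eqref{dec} all these quantities are bounded by $Ce^{-|t|}$, uniformly in $\eps$, and \eqref{weak} follows by dominated convergence.
\end{proof}

By \eqref{E2}, the error $\EE_\eps(\tilde G,\tilde e)$ vanishes for $|t|\ge3$ and also for $\eps=0$. So it is $O(\eps)$, and by \eqref{cons} the same is true of
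$$g_j=\eps\dv\tilde\cJ_j,\qquad f=\eps\dv\tilde\cT.$$
To cancel these errors we need better estimates for their averages across the layer. Let $\jmath=\det(P+\eps tA)|_{\nu^\perp}$. For a function $g$ supported in $|t|\le3$, put $\langle g\rangle(p)=\int g\,\jmath\,dt$.

\begin{Lemma}\label{L:av}
We have $\langle g_j\rangle=O(\eps^2)$. If $Y$ is a constant field or an infinitesimal rotation of $\R^n$, then $\langle f\cdot Y\rangle=O(\eps^3)$.
\end{Lemma}

\begin{proof}
Let $\varphi$ be a test function in the interior of $S_1$. Extend it to be constant along the normals near $\Sigma$, and cut it off at a fixed distance. By \eqref{weak} and Lemma \ref{L:lift},
$$\frac1\eps\int_\Sigma\langle g_j\rangle\varphi=-\frac1\eps\int\tilde\cJ_j\cdot\nabla\varphi\,dx\ \longrightarrow\ -\Lambda\int_\Sigma J_j\cdot\nabla\varphi=0.$$
As $\langle g_j\rangle$ is smooth in $(\eps,p)$, it is $O(\eps^2)$. By the symmetry of the stresses, $f\cdot Y=\eps\dv(\tilde\cT Y)$ and $\dv_\Sigma(TY)=0$, so the same argument gives $\langle f\cdot Y\rangle=O(\eps^2)$. By Lemma \ref{L:app} this average is odd in $\eps$. Hence it is $O(\eps^3)$.
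\end{proof}

From now on $\eps>0$. In the next four lemmas all the data and all the corrections are supported in $|t|\le3$.

\begin{Lemma}\label{L:div}
If $g=O(\eps)$ and $\langle g\rangle=O(\eps^{k+1})$, with $k\ge1$, there is a vector field $\bn$ such that $\eps\dv\bn=g$, $\bn=O(\eps)$ and $P\bn=O(\eps^k)$.
\end{Lemma}

\begin{proof}
For a tangent field $Z(p,t)$ and a function $y(p,t)$ we have
\begin{equation}\label{fermi}
\dv\Big(\jmath^{-1}\big[(P+\eps tA)Z+y\nu\big]\Big)=\jmath^{-1}\big(\dv_\Sigma Z+\eps^{-1}\partial_ty\big).
\end{equation}
Solve $\Delta_\Sigma\varphi=\langle g\rangle/\eps$ in $S_1$ with $\varphi=0$ on $\partial S_1$. Elliptic estimates give $\varphi=O(\eps^k)$. With $\rho$ as in Proposition \ref{P:flat}, take $Z=\rho(t)\nabla_\Sigma\varphi$ and $y=\int_{-\infty}^t(\jmath g-\rho\langle g\rangle)\,dt'$.
\end{proof}

The stress is corrected by means of Belinfante's symmetrization \cite{Bel}.

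\begin{Lemma}\label{L:stress}
There is a field of symmetric matrices $\sigma=O(\eps)$ with $\eps\dv\sigma=-f$.
\end{Lemma}

\begin{proof}
Lemmas \ref{L:av} and \ref{L:div} give fields $\bn_i=(n_{ik})_k=O(\eps)$ with $\eps\dv\bn_i=-f_i$ and $P\bn_i=O(\eps^2)$. Now
$$n_{ik}-n_{ki}=\dv(x_k\bn_i-x_i\bn_k)+\eps^{-1}(x_kf_i-x_if_k).$$
The average of the first term on the right is $O(\eps^2)$, since by \eqref{fermi} it involves only $P\bn_i$ and $P\bn_k$. The average of the second is $O(\eps^2)$ by Lemma \ref{L:av}. Applying Lemma \ref{L:div} again, we find $m_{ikl}=-m_{kil}=O(\eps)$ with $\eps\sum_l\partial_lm_{ikl}=n_{ik}-n_{ki}$. Put
$$c_{ikl}=\tfrac12(m_{ikl}-m_{ilk}-m_{kli}),\qquad\sigma_{ik}=n_{ik}-\eps\sum_l\partial_lc_{ikl}.$$
Since $c_{ikl}=-c_{ilk}$, we have $\eps\dv\sigma=-f$. Since $c_{ikl}-c_{kil}=m_{ikl}$, the matrix $\sigma$ is symmetric.
\end{proof}

The correction of the currents has to agree with that of the stress. This is where the freeness of $\Theta$ is used.

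\begin{Lemma}\label{L:cur}
There are a function $e'=O(\eps)$ and an $N\times n$ matrix $\bj=O(\eps)$, with rows $\bj_j$, such that
$$\eps\dv\bj_j=-g_j,\qquad P\,\bj^\top K_\eps=e'P-P\sigma P.$$
\end{Lemma}

\begin{proof}
Lemmas \ref{L:av} and \ref{L:div} give $\bj'=O(\eps)$ satisfying the first equation. Choose $e'$ so that
$$Q=e'P-P\sigma P-P\,\bj'^\top K_\eps$$
has zero trace. We look for fields $Z_j$, tangent to the parallel hypersurfaces $\{t=\text{const}\}$ and divergence free on each of them, with $\sum_jZ_j\otimes\nabla\Theta_j=Q$. Such fields are divergence free in $\R^n$, so adding them to the rows of $\bj'$ will prove the lemma.

We use tensor notation on a parallel hypersurface, with its Levi-Civita connection. Since $\Theta$ is free, there is an $\R^N$-valued symmetric tensor $L^{ik}$ such that
$$L^{ik}\cdot\nabla_a\Theta=0,\qquad L^{ik}\cdot\nabla_a\nabla_b\Theta=\tfrac12(\delta^i_a\delta^k_b+\delta^i_b\delta^k_a).$$
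We take the solution of least norm, which is smooth in $(p,\eps t)$. Set
$$y^{ab}=-\frac2{n-1}\big(Q^a_cL^{cb}-Q^b_cL^{ca}\big),\qquad Z^a=\nabla_by^{ab}.$$
The $N$ components of $Z$ are $O(\eps)$, and they are divergence free because $y^{ab}$ is antisymmetric. Since $y^{ab}\cdot\nabla_i\Theta=0$,
$$Z^a\cdot\nabla_i\Theta=-y^{ab}\cdot\nabla_b\nabla_i\Theta=\frac1{n-1}\big(nQ^a_i-(\tr Q)\delta^a_i-Q^a_i\big)=Q^a_i.\qedhere$$
\end{proof}

\begin{Lemma}\label{L:h}
There is a symmetric tensor $h$, independent of $\theta$, whose components in the coordinates $(p,t,\theta)$ are $O(\eps)$, such that $\EE_\eps(\tilde G+h,\tilde e+e')=0$.
\end{Lemma}

\begin{proof}
Let $K^+$ be the pseudoinverse of $K_\eps$, so that $K^+K_\eps=P$. By Lemma \ref{L:cur} the matrix $K_\eps^\top\bj P$ is symmetric. Hence
$$M'=\bj PK^++(\bj PK^+)^\top-(K^+)^\top K_\eps^\top\bj PK^+$$
is symmetric, is $O(\eps)$ and satisfies $M'K_\eps=\bj P$. Define $h$ by
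$$h(X_i,X_k)=e'\delta_{ik}-\sigma_{ik},\qquad h(X_i,\partial_{\theta_j})=\bj_{ji},\qquad h(\partial_{\theta_j},\partial_{\theta_l})=M'_{jl}.$$
By \eqref{cons}, $\EE_\eps(\tilde G+h,\tilde e+e')=0$. It remains to estimate $h$ in the coordinates $(p,t,\theta)$.

Since $\partial_t=\sum_i\nu_iX_i$, the $tt$, $t\theta$ and $\theta\theta$ components are $O(\eps)$. Let $\partial_p$ be a coordinate field of $\Sigma$ and let $\tau=\partial_px\in\nu^\perp$. Then
$$\eps\partial_p=\sum_i\tau_iX_i-(K_\eps\tau)\cdot\partial_\theta.$$
The identity $M'K_\eps=\bj P$ shows that the $p\theta$ components vanish. The second identity of Lemma \ref{L:cur} then shows that the $pp$ components vanish too. Also $h(\eps\partial_p,\partial_t)=O(\eps)$. Thus $h=O(1)$, and only its $pt$ components are not yet known to be $O(\eps)$.

The coefficients of $\EE_\eps$ are smooth in $\eps$, so
$$\EE_0(h,e')=\EE_\eps(h,e')+O(\eps)=-\EE_\eps(\tilde G,\tilde e)+O(\eps)=O(\eps).$$
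At $\eps=0$ the fields $X_i$ and $[X_i,\partial_p]$ are combinations of $\partial_t$ and the $\partial_{\theta_j}$. Therefore \eqref{E1} gives
$$\EE_0(h,e')(\partial_p)=\partial_t\,h(\partial_t,\partial_p)+O(\eps).$$
Integrating from $t=-3$ we conclude that $h(\partial_t,\partial_p)=O(\eps)$.
\end{proof}

We can now produce exact solutions. Let $b_\ell=1+\sup_{\XX_\ell}|U|$ and
$$\OO_{\mathcal I}=\{\xi\in\R^m:\ \xi_0>\beta(6),\ \ \xi_v/\xi_0\in\mathcal I,\ \ |\xi|<b_\ell\}.$$

\begin{Proposition}\label{P:curved}
For $\eps$ in a sequence tending to $0$ there are $R_\eps\in C_c^\infty(\OO_{\mathcal I})$ and solutions $u_\eps$ of \eqref{AC} in $O$, for the potential $W_0+R_\eps$, such that:
\begin{description}
\item[$(i)$] $R_\eps\to0$ in $C^\infty(\R^m)$;
\item[$(ii)$] $|u_\eps|<b_\ell$, and every value of $u_\eps$ with $\xi_0>\beta(6)$ lies in $\OO_{\mathcal I}$;
\item[$(iii)$] $e_\eps(u_\eps)\,dx\rightharpoonup\Lambda_\ell F\delta_\Sigma$ and $T_\eps(u_\eps)\,dx\rightharpoonup\Lambda_\ell T\delta_\Sigma$ in $O$;
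\item[$(iv)$] $u_\eps\to\a_\pm$ uniformly on $O\cap\{\pm r\ge\delta\}$, for every $\delta>0$.
\end{description}
\end{Proposition}

\begin{proof}
Multiply $h$ by a function of $p$ which is supported in the interior of $S_1$ and equals $1$ on an open neighbourhood $S'$ of $S_0$. By $(N_2)$ there are maps $U_\eps\to U_0$, equal to $\tilde U_\eps$ for $|t|\ge4$, with $U_\eps^*\delta=\tilde G+h$ over $S'$. Put
$$w_\eps=\tilde e+e'-\tfrac12\sum_i|X_iU_\eps|^2,\qquad\Xi_\eps=\sum_iX_i^2U_\eps.$$
By Lemma \ref{L:h} and \eqref{E2}, the triples $(U_\eps,w_\eps,\Xi_\eps)$ are compatible on $S'\times(-8,8)\times\TT^N$. By Proposition \ref{P:flat} they converge to $(U_0,W_0\circ U_0,\nabla W_0\circ U_0)$.

For small $\eps$, the points of $O$ with $|r|\le7\eps$ project into $S_0$. Define $u_\eps=U_\eps(p,t,\Theta(p)/\eps)$ at these points. For $|r|\ge4\eps$, let $u_\eps$ have first component $\operatorname{sign}r$, components $\psi_\eps^{\alpha,\omega,s}$ for $s\le3$, and all other components zero. The two definitions agree. By the convergence of $\tilde U_\eps$ and $U_\eps$ and by \eqref{dec},
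\begin{equation}\label{unif}
\xi_0(u_\eps)-\beta(r/\eps)\to0\quad\text{uniformly in }O,
\end{equation}
and $(ii)$ and $(iv)$ follow in the same way.

For $5\le|t|\le7$ we have $\xi_0(U_\eps)<\beta(4)$. By \eqref{W0} and Lemma \ref{L:app}, $W_0$ fits our triples there. Apply Lemma \ref{L:ext}$(ii)$ with
$$W_1=W_0,\qquad\OO=\OO_{\mathcal I},\qquad\CC=S_0\times[-5,5]\times\TT^N,\qquad\CC'=S_0\times[-7,7]\times\TT^N.$$
We obtain $R_\eps\to0$ such that $W_0+R_\eps$ fits the triple on all of $\CC'$. Hence, for $|r|\le7\eps$,
$$\eps^2\Delta u_\eps=\Xi_\eps=\nabla(W_0+R_\eps)(u_\eps).$$
For $|r|\ge7\eps$, \eqref{unif} gives $\xi_0(u_\eps)<\beta(6)$. There $W_0+R_\eps=W_*$, and the equation follows from \eqref{dec}.

Finally, near $\Sigma$ we have $e_\eps(u_\eps)=\eps^{-1}(\tilde e+e')$ and $T_\eps(u_\eps)=\eps^{-1}(\tilde\cT+\sigma)$. The corrections $e'$ and $\sigma$ are $O(\eps)$ and supported in $|r|\le3\eps$. Thus $(iii)$ follows from \eqref{weak} and \eqref{dec}.
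\end{proof}

\section{Limit interfaces}

In this section we prove the results stated in the Introduction.

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $O$ range over the finite unions of open balls with rational centres and radii. With a datum over $O$ we associate the triple $(r|_{\overline O},F\delta_\Sigma,T\delta_\Sigma)$. We use uniform convergence for the first entry and convergence against $C_c(O)$ for the other two. Since the first measure is positive and dominates the second, these triples lie in a separable metrizable space. For each $O$ and $\ell$, choose a countable family of data of level $\ell$ over $O$ whose triples are dense among the triples of all such data. Arrange all the chosen data in one sequence, in which each appears infinitely often. Let $O_k$, $\ell_k$ and $(r_k,F_k\delta_{\Sigma_k},T_k\delta_{\Sigma_k})$ belong to its $k$-th term.

Choose pairwise disjoint open intervals $\mathcal I_k\subset(\ell_k+\frac14,\ell_k+\frac34)$. Apply Proposition \ref{P:curved} to the $k$-th datum and to $\mathcal I_k$. Taking $\eps_k\le1/k$ small enough, we obtain $R_k$ and $u_k$ such that:
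\begin{itemize}
\item $\|R_k\|_{C^k(\R^m)}\le2^{-k}\beta(6)^2/8$;
\item the energy and stress measures of $u_k$ are within $1/k$ of $\Lambda_{\ell_k}(F_k,T_k)\delta_{\Sigma_k}$, in a metric for weak convergence fixed once for each $O$;
\item $|u_k-\a_\pm|\le1/k$ on $O_k\cap\{\pm r_k\ge1/k\}$.
\end{itemize}
Define
$$W=W_0+\sum_{k\ge1}R_k.$$
The series converges in $C^\infty(\R^m)$. By \eqref{W0}, $W=W_*$ on $\{\xi_0\le\beta(6)\}$ and $W\ge\beta(6)^2/8$ on the complement. So $W$ satisfies $(W_1)$ and $(W_2)$, and its zeros are $\a_\pm$. The sets $\OO_{\mathcal I_k}$ are disjoint. By Proposition \ref{P:curved}$(ii)$, $R_j$ and $\nabla R_j$ vanish on the image of $u_k$ whenever $j\ne k$. Hence every $u_k$ solves \eqref{AC} for the same potential $W$, and its energy and stress are unchanged.

Now let $\Sigma$, $F$, $T$ and $\Omega\Subset D$ be given. Choose $O$ with $\Omega\Subset O\Subset D$, and a level $\ell$ of the resulting datum. There is a subsequence along which $O_k=O$, $\ell_k=\ell$ and the triples converge to the given one. Along it $|u_k|<b_\ell$, and the energy and stress measures converge in $O$ to $\Lambda_\ell F\delta_\Sigma$ and $\Lambda_\ell T\delta_\Sigma$. In particular the energies in $\Omega$ are bounded. Since $r_k\to r$ uniformly, $u_k$ converges to $\a_\pm$ as stated.
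\end{proof}

\begin{Remark}\label{R:coer}
If we use only the levels $\ell\le\ell_0$, both in Proposition \ref{P:flat} and in the proof above, then $W=W_*$ outside a compact set. This potential satisfies the coercivity condition of \cite{Be} and produces all the data of level at most $\ell_0$.
\end{Remark}

\begin{proof}[Proof of Theorem \ref{T:nec}]
The relations $\dv T_\eps=0$ and $-e_\eps I\le T_\eps\le e_\eps I$ pass to the limit. Let $\varphi\in C^\infty(\R^m)$ equal $\frac12|\xi-\a|^2$ near each zero $\a$ of $W$. The solutions are uniformly bounded, so $\eps|\nabla u|\le C$ at distance at least $\eps$ from $\partial\Omega$. There we have
$$\eps^2\Delta\varphi(u)=\eps^2\sum_iD^2\varphi(u)(\partial_iu,\partial_iu)+\nabla\varphi(u)\cdot\nabla W(u)\ge\eps^2|\nabla u|^2-C'W(u).$$
Indeed, near a zero $(\xi-\a)\cdot\nabla W(\xi)\ge0$, and away from the zeros $W$ is bounded below on bounded sets.

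Divide by $\eps$ and note that $\eps\Delta\varphi(u)\to0$ in the sense of distributions. If $\mu_W$ is a weak limit of $\eps^{-1}W(u)\,dx$, we obtain $\mu\le(1+C'/2)\mu_W$. Since $\tr T_\eps=(n-2)e_\eps+2W(u)/\eps$, it follows that $\tr\hat T\ge n-2+c$ for some $c\in(0,1)$.

Suppose that the support of $\mu$ is a smooth hypersurface $\Sigma$, with local signed distance $r$. Testing $\dv\cT=0$ with the fields $\psi\,r\,\e_i$ and then $\psi\nabla r$, where $\psi$ is a test function, gives $\hat T\nu=0$ and $\hat T:A=0$. The matrix $\Gamma=P-\hat T$ therefore satisfies
$$\Gamma\ge0,\qquad\tr\Gamma\le1-c,\qquad\Gamma:A=H.$$
In particular $\hat T\ge cP$, so $A$ is either zero or indefinite. Hence
$$(1-c)\kappa_{\min}\le H\le(1-c)\kappa_{\max}$$
$\mu$-almost everywhere, and by continuity everywhere on $\Sigma$. If $A\neq0$, these inequalities force $\kappa_{\min}<0<\kappa_{\max}$, and \eqref{law} follows.
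\end{proof}

\begin{proof}[Proof of Corollary \ref{C:iff}]
Clearly $(ii)$ implies $(i)$. Assume $(i)$. Since $\tr\hat T\ge n-2+c$, the measure $\mu$ has a density with respect to $\delta_\Sigma$, and its support is $\Sigma\cap\Omega$. Theorem \ref{T:nec} gives $\dv(T\delta_\Sigma)=0$, $T\nu=0$ and $\tr T-(n-2)\lambda_{\max}(T)\ge c\|T\|$, where $\|T\|$ is the operator norm. This inequality holds almost everywhere, hence everywhere, and $(iii)$ follows.

If $(iii)$ holds, a partition of unity gives a smooth $F$ with $\lambda_{\max}(T)<F$ and $(n-2)F<\tr T$. Theorem \ref{T:main} then gives $(ii)$.
\end{proof}

\begin{Remark}\label{R:ex}
Let $\Sigma$ be a graph, parametrized by $x(y)=(y,\varphi(y))$, $y\in\R^{n-1}$. For a field of symmetric matrices $S(y)$ put
$$T=(1+|\nabla\varphi|^2)^{-1/2}\sum_{a,b}S^{ab}\,\partial_ax\otimes\partial_bx.$$
The equation $\dv(T\delta_\Sigma)=0$ reads $\sum_{a,b}\partial_b(S^{ab}\partial_ax)=0$, that is,
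\begin{equation}\label{graph}
\dv S=0,\qquad S:D^2\varphi=0.
\end{equation}
For $n=3$, the inequality in Corollary \ref{C:iff}$(iii)$ says that $S>0$. The choice $S=I$ thus covers every harmonic function $\varphi$.
\end{Remark}

\begin{proof}[Proof of Corollary \ref{C:curv}]
Condition \eqref{law} implies $\kappa_{\min}<0<\kappa_{\max}$. Write $\Sigma$ near the point as a graph with $\nabla\varphi(0)=0$, $D^2\varphi(0)$ diagonal and $\varphi_{11}(0)>0>\varphi_{22}(0)$. By \eqref{law} there is a matrix $\Gamma>0$ with $\tr\Gamma<1$ and $\Gamma:D^2\varphi(0)=\Delta\varphi(0)$. Then $S_\circ=I-\Gamma$ satisfies
$$S_\circ:D^2\varphi(0)=0,\qquad\tr S_\circ>(n-2)\lambda_{\max}(S_\circ).$$
We look for $S$ in the form
$$S=S_\circ+\psi_{22}\,\e_1\otimes\e_1-\psi_{12}(\e_1\otimes\e_2+\e_2\otimes\e_1)+\psi_{11}\,\e_2\otimes\e_2.$$
Then $\dv S=0$, and \eqref{graph} reduces to
$$\varphi_{11}\psi_{22}-2\varphi_{12}\psi_{12}+\varphi_{22}\psi_{11}=-S_\circ:D^2\varphi.$$
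Near the origin this is a strictly hyperbolic linear equation in $(y_1,y_2)$, in which the other variables are parameters. Let $\psi$ be its smooth local solution with zero Cauchy data on $\{y_2=0\}$. The right-hand side vanishes at the origin, so $S(0)=S_\circ$. Hence Corollary \ref{C:iff}$(iii)$ holds near the point, and Theorem \ref{T:main} applies.
\end{proof}

\begin{Remark}\label{R:mon}
Let $\Sigma=\R^{n-1}\times\{0\}$ and $\varrho(y)=(\delta^2+|y|^2)^{1/2}$, with $0<\delta<1$. For $n\ge3$ the pair
$$T=(\Delta\varrho)P-D^2\varrho,\qquad F=\Delta\varrho-\frac{\delta^2}{2\varrho^3}$$
is admissible, and $F$ is comparable to $1/\varrho$. For $n=2$ take $T=P$ and $F=2+\delta/\varrho^2$. In both cases Theorem \ref{T:main} gives a limit measure for which $\mu(B_r)/\mu(B_1)$ is comparable to $r^{n-2}$ for $\delta\le r\le1$, with constants independent of $\delta$. So no estimate $\mu(B_r)\le Cr^\gamma\mu(B_1)$, with $\gamma>n-2$ and $C$ depending only on $W$, holds for all the limits of our system.
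\end{Remark}

\begin{thebibliography}{99}\small

\bibitem{ABG} S. Alama, L. Bronsard, C. Gui, \emph{Stationary layered solutions in $\R^2$ for an Allen-Cahn system with multiple well potential}, Calc. Var. Partial Differential Equations 5 (1997), 359--390.

\bibitem{Al} F. Alessio, \emph{Stationary layered solutions for a system of Allen-Cahn type equations}, arXiv:1211.5751.

\bibitem{Ali} N. D. Alikakos, \emph{Some basic facts on the system $\Delta u-W_u(u)=0$}, Proc. Amer. Math. Soc. 139 (2011), 153--162.

\bibitem{Ba} S. Baldo, \emph{Minimal interface criterion for phase transitions in mixtures of Cahn-Hilliard fluids}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 7 (1990), 67--90.

\bibitem{Bel} F. J. Belinfante, \emph{On the current and the density of the electric charge, the energy, the linear momentum and the angular momentum of arbitrary fields}, Physica 7 (1940), 449--474.

\bibitem{Be} F. Bethuel, \emph{Asymptotics for two-dimensional vectorial Allen-Cahn systems}, Acta Math. 234 (2025); arXiv:2003.10189.

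\bibitem{BLO} F. Bethuel, D. Liu, R. Oliver-Bonafoux, \emph{Pseudo-profiles for vectorial Allen-Cahn systems}, arXiv:2611.17611.

\bibitem{DFWW} Z. Dai, H. Fu, H. Wang, W. Wang, \emph{Asymptotics for two-dimensional parabolic vectorial Allen-Cahn systems}, arXiv:2609.27596.

\bibitem{FT} I. Fonseca, L. Tartar, \emph{The gradient theory of phase transitions for systems with two potential wells}, Proc. Roy. Soc. Edinburgh Sect. A 111 (1989), 89--102.

\bibitem{Gr} M. Gromov, \emph{Partial Differential Relations}, Springer, Berlin, 1986.

\bibitem{Gu} M. G\"unther, \emph{Zum Einbettungssatz von J. Nash}, Math. Nachr. 144 (1989), 165--187.

\bibitem{HT} J. E. Hutchinson, Y. Tonegawa, \emph{Convergence of phase interfaces in the van der Waals-Cahn-Hilliard theory}, Calc. Var. Partial Differential Equations 10 (2000), 49--84.

\bibitem{LT} T. Laux, K. Takasao, \emph{Convergence of a vector-valued Allen-Cahn system to Brakke's multiphase mean curvature flow}, arXiv:2608.26842.

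\bibitem{Na} J. Nash, \emph{The imbedding problem for Riemannian manifolds}, Ann. of Math. 63 (1956), 20--63.

\bibitem{PR} F. Pacard, M. Ritor\'e, \emph{From constant mean curvature hypersurfaces to the gradient theory of phase transitions}, J. Differential Geom. 64 (2003), 359--423.

\bibitem{Sch} M. Schatzman, \emph{Asymmetric heteroclinic double layers}, ESAIM Control Optim. Calc. Var. 8 (2002), 965--1005.

\bibitem{T1} T. Tao, \emph{Finite time blowup for a supercritical defocusing nonlinear wave system}, Anal. PDE 9 (2016), 1999--2030.

\bibitem{T2} T. Tao, \emph{On the universality of potential well dynamics}, Dyn. Partial Differ. Equ. 14 (2017), 219--238.

\end{thebibliography}
\end{document}
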